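\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{convent}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\K}{\mathbf K}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}

\title{The Regge theorem for polyhedra of bounded total curvature}
\author{Claude}
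\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Regge theorem does not depend on the way the polyhedra are built: \emph{if polyhedra converge to a closed Riemannian manifold in the Lipschitz sense, with bounded total absolute curvature, then their polyhedral curvature converges to the scalar curvature.} Nothing is assumed on the size or shape of the simplices, nor on the signs of the defect angles. The same holds for smooth metrics whose curvature tensor is bounded in $L^1$, and the limit metric may be merely continuous. This extends to all dimensions the convergence of curvature in Alexandrov's theory of surfaces. The proof rests on a new $L^1$ estimate for the curvature along the Ricci flow.
\end{abstract}

The first part of this text deals with the Ricci flow. The second draws the consequences for polyhedra.

Regge \cite{R} attached to a polyhedron a curvature carried by its faces of codimension two. In dimension $2$, Alexandrov's theory \cite{AZ} tells when this curvature passes to the limit: it is enough that the metrics converge and that the total absolute curvature stays bounded. In higher dimensions, Cheeger, M\"uller and Schrader \cite{CMS}, then Meyer and Toubiana \cite{MT}, proved convergence for one family of polyhedra, those having small thick simplices and geodesic edge lengths. We show that Alexandrov's criterion holds in every dimension, the convergence of metrics being understood in the Lipschitz sense.

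\part*{Introduction}

\begin{convent}
Throughout, $M$ is a closed connected smooth manifold of dimension $n\geq3$. A \emph{polyhedron} is a finite simplicial complex homeomorphic to $M$, made of Euclidean simplices and equipped with its length metric. A \emph{bone} $\xi$ is an $(n-2)$-simplex. Its \emph{defect angle} $\alpha_\xi$ is $2\pi$ minus the sum of the dihedral angles along $\xi$. The curvature tensor $R$ of a smooth metric is seen as a $2$-form with values in $2$-forms, normed so that $|R|=1$ on $\mathbf S^2\times\mathbb R^{n-2}$.
\end{convent}

\begin{defn}
Let $g$ be a continuous Riemannian metric on $M$. An \emph{$\eps$-approximation} $X$ of $(M,g)$, with its \emph{curvature measure} $\mu_X$ on $M$ and its \emph{total curvature} $\K(X)$, is one of the following.

$(i)$ A polyhedron with a $(1+\eps)$-bi-Lipschitz homeomorphism $F:M\to X$. We set
\[
\int\varphi\,d\mu_X=2\sum_\xi\alpha_\xi\int_\xi\varphi\circ F^{-1}\,d\vol_{n-2}\,,\qquad \K(X)=\sum_\xi|\alpha_\xi|\vol_{n-2}(\xi)\,.
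\]

$(ii)$ A smooth metric $\gamma$ on $M$ with $|\gamma-g|_g\leq\eps$. We set $\mu_\gamma=\scal_\gamma\,d\vol_\gamma$ and $\K(\gamma)=\int|R_\gamma|\,d\vol_\gamma$.
\end{defn}

\begin{thm}\label{A}
For any smooth metric $g$ on $M$, there exist $\eps_0>0$ and $C$ such that every $\eps$-approximation $X$ of $(M,g)$ with $\eps\leq\eps_0$ verifies, for all $\varphi\in C^2(M)$,
\[
\Big|\int\varphi\,d\mu_X-\int\varphi\,\scal_g\,d\vol_g\Big|\leq C\,\eps\,\big(1+\K(X)\big)\,\|\varphi\|_{C^2}\,.
\]
\end{thm}

\begin{thm}\label{B}
Let $g$ be a continuous metric on $M$, and let $X_i$ be $\eps_i$-approximations of $(M,g)$ with $\eps_i\to0$ and $\sup_i\K(X_i)<\infty$. Then $\mu_{X_i}$ converges weakly to a signed measure which depends only on $g$. If $g$ is smooth, this measure is $\scal_g\,d\vol_g$, and $\K(g)\leq\liminf\K(X_i)$.
\end{thm}

Thus the scalar curvature is a well-defined measure on any continuous metric which is a limit with bounded total curvature. As for surfaces, one sign of the curvature controls the other.

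\begin{cor}\label{C}
Let $g$ be smooth and let $X_i$ be $\eps_i$-approximations with $\eps_i\to0$. The bound on $\K(X_i)$ holds, hence also the conclusions of theorem \ref{B}, in each of the following cases.

$(i)$ The $X_i$ are polyhedra, and the sum of $|\alpha_\xi|\vol_{n-2}(\xi)$ over the bones of negative defect (or over those of positive defect) stays bounded.

$(ii)$ The $X_i$ are smooth, with a common lower (or upper) bound on sectional curvature.
\end{cor}

\begin{rem}
Neither hypothesis can be dropped, already for smooth metrics on a flat torus. A conformal metric $e^{2v}g$ has total scalar curvature $(n-1)(n-2)\int e^{(n-2)v}|dv|^2$.

First take $v=N^{-1}\sin(Nx_1)$. Then $\eps\asymp1/N$ and $\K\asymp N$, while the total scalar curvature tends to a positive number. So the factor $\eps\K$ in theorem \ref{A} has the right order.

Next take a fixed bump function $v\geq0$, and put $N$ copies of it, shrunk by the factor $N^{-1/(n-2)}$, on a grid of spacing $N^{-1/n}$. Distances converge uniformly to the flat ones, because a minimising flat segment meets $O(N^{1/n})$ bumps. But $\K$ and the total scalar curvature are positive and independent of $N$. So, for $n\geq3$, uniform convergence of distances is not enough.
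\end{rem}

\noindent\emph{Nota Bene.} The polyhedra of \cite{MT} are $O(\rho^2)$-approximations with bounded $\K$, where $\rho$ is the mesh. On a closed manifold, their Regge theorem is therefore a special case of theorem \ref{A}.

The results closest to ours need a sign. Perelman proved the convergence of scalar curvature under Lipschitz convergence with a lower bound on sectional curvature; see \cite[appendix B]{P}, where polyhedra with a one-sided bound are also discussed. Lebedeva and Petrunin \cite{LP} extended this to the whole curvature tensor and to noncollapsed limits. Corollary \ref{C} contains Perelman's theorem. Gromov \cite{Gr} showed that lower bounds on scalar curvature survive uniform limits, and Bamler \cite{Ba} reproved this with the Ricci flow; see also \cite{BG}. Lower bounds on the total scalar curvature under stronger convergences are studied in \cite{Ha}. The finite element estimates of \cite{GNSW} concern shape-regular meshes and, for $n\geq3$, do not cover piecewise flat metrics converging at first order.

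\medskip
Part 1 proves the central theorem \ref{central}. Start the Ricci flow from a metric $\eps$-close to a smooth one. Then $|R|\ls\eps/t$, and the obvious inequality $\frac d{dt}\int|R|\ls\frac\eps t\int|R|$ is useless, since $dt/t$ is not integrable. The difficulty is a real one: near a bone, the curvature has critical size at all scales. However, the nonlinear terms which matter vanish on the curvature tensors of products $\text{surface}\times\mathbb R^{n-2}$, and the second Bianchi identity forces curvature which stays concentrated to be of this type. Our task is to make the deviation from this type summable over the scales.

Section \ref{algebra} contains the algebra. Section \ref{density} writes $R=u\nu$, with $u$ a positive density and $|\nu|\leq1$. Section \ref{weights} builds a weight, and section \ref{estimates} establishes four inequalities which close on each other.

Several tools are borrowed. The heat operator is the one used in \cite{BCW}. Lemma \ref{pointwise} adapts Hamilton's gradient estimate \cite{H2}. The tensor $H$ below is the Harnack expression of Li--Yau and Chow--Hamilton \cite{LY,CH}, although we do not prove that it has a sign. The functional of lemma \ref{gain} is a heat flow monotone quantity as in \cite{BCT}. The idea of playing the loss of $L^1$ norm under the heat flow against a differential constraint is found, for linear problems, in Stolyarov's work \cite{St}.

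Part 2 rounds off the polyhedra and proves the theorems.

We claim nothing on the convergence of the whole curvature tensor or of the higher Lipschitz--Killing curvatures. The semi-Riemannian case raised in \cite{MT} is also left aside, since the Ricci flow is not parabolic there.

\part{The total curvature along the Ricci flow}

\section{Riemannian background}

\begin{convent}
A smooth metric $\bar g$ is \emph{normalised} if its injectivity radius is $\geq1$ and its curvature, with its first ten derivatives, is bounded by $1$. Any smooth metric becomes normalised when multiplied by a large constant. In this part, a normalised $\bar g$ is fixed. The constants in $\ls$ and $O(\cdot)$ depend only on $n$, and $\eps$ is small in terms of $n$.
\end{convent}

Let $g(t)$ be the Ricci--DeTurck flow with background $\bar g$, starting from a smooth metric $\gamma$. The tensor $e=g(t)-\bar g$ satisfies
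\begin{equation}\label{deturck}
\partial_te=g^{ab}\bar\nabla_a\bar\nabla_be+\bar\nabla e*\bar\nabla e+O(1)\,,
\end{equation}
where the coefficients and the last term are smooth functions of $e$.

\begin{prop}\label{simon}
If $|\gamma-\bar g|\leq\eps$, the flow exists on $[0,\tau]$ with $\tau=\eps$, and
\[
|e|+t^{1/2}|\bar\nabla e|+t|\bar\nabla^2e|+t|R|\ls\eps\,,\qquad|\bar\nabla^3e|\ls t^{-3/2}.
\]
\end{prop}

\begin{proof}
Simon \cite{Si} proved that, for $\eps\leq\eps(n)$, the flow exists for a time depending only on $n$, stays close to $\bar g$ and verifies $|\bar\nabla^je|\ls t^{-j/2}$ for $1\leq j\leq4$. The maximum principle applied to $|e|^2$ gives $|e|\leq\eps+Ct$. Now view \eqref{deturck} as a linear equation for $e$. Schauder's estimates at scale $\sqrt t$ give $t^{1/2}|\bar\nabla e|+t|\bar\nabla^2e|\ls\eps+t$.
\end{proof}

\begin{thm}\label{central}
In this situation, one has for all $t\leq\tau$ and $\varphi\in C^2(M)$
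\[
\K(g(t))\leq(1+C\eps)\,\K(\gamma)\,,\qquad\Big|\int\varphi\,d\mu_{g(t)}-\int\varphi\,d\mu_\gamma\Big|\leq C\eps\,\K(\gamma)\,\|\varphi\|_{C^2(\bar g)}\,,
\]
where $C$ depends only on $n$.
\end{thm}

The rest of part 1 proves this theorem. We multiply $\eps$ by a constant, so that $t|R|\leq\eps$ and $\tau\leq\eps$.

Up to diffeomorphisms, $g(t)$ is a Ricci flow. Denote by $D_t$ the time derivative along this Ricci flow, made compatible with the metric by Uhlenbeck's trick. Norms, $\nabla$, $\Delta$ and volumes refer to $g(t)$, and indices refer to orthonormal frames. The DeTurck vector field is $O(\eps t^{-1/2})$, so a function $\zeta$ on $M$ which does not depend on $t$ verifies
\begin{equation}\label{fixed}
|D_t\zeta|+|\Delta\zeta|\ls|\bar\nabla^2\zeta|+\eps t^{-1/2}|\bar\nabla\zeta|\,.
\end{equation}
Set $\Box=D_t-\Delta-\scal$. For tensor fields $U$ and $\Theta$,
\begin{equation}\label{dual}
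\frac d{dt}\int\langle U,\Theta\rangle=\int\langle\Box U,\Theta\rangle+\int\langle U,(D_t+\Delta)\Theta\rangle\,.
\end{equation}
Write $\cR_{ij}=[\nabla_i,\nabla_j]$ and $R(B)_{ij}=R_{ipjq}B_{pq}$, the sign being such that $R(g)=\Ric$. We use the classical formulas (see \cite{H1})
\begin{gather}
\Box R=N(R)\,,\qquad\Box\scal=2|\Ric|^2-\scal^2,\qquad(D_t-\Delta)\Ric=2R(\Ric)\,,\notag\\
(D_t-\Delta)\nabla_iU=\nabla_i(D_t-\Delta)U+2\cR_{ij}\nabla_jU\,.\label{commute}
\end{gather}
Here $N$ is a quadratic polynomial. It vanishes on the curvature tensors of $\text{surface}\times\mathbb R^{n-2}$, since the Gauss curvature of a two-dimensional Ricci flow is annihilated by $\Box$.

\section{On how far a curvature tensor is from that of a bone}\label{algebra}

Let $\nu$ be an algebraic curvature tensor on $\mathbb R^n$ with $|\nu|\leq1$. Denote by $r(\nu)$ and $s(\nu)$ its Ricci and scalar contractions. For a covector $x$, the product $x\wedge\nu$ acts on the first pair of indices. Set
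\[
\cC=\{\lambda\,\omega\otimes\omega\mid\omega\text{ a unit decomposable $2$-form},\ \tfrac14\leq|\lambda|\leq1\}\,.
\]

\begin{defn}
A \emph{null function} is a smooth $O(n)$-equivariant tensor-valued function of $\nu$ which vanishes on $\cC$. The letter $\phi$, with or without an index, always denotes a null function. Only finitely many will occur.
\end{defn}

For instance, $N$ and $2|r|^2-s^2$ are null. So is the action on $\nu$ of its own curvature endomorphisms, since rotations in the plane of $\omega$ fix $\omega$.

For $\nu\neq0$, define the symmetric matrix $\Pi_0(x,x)=|\iota_x\nu|^2/|\nu|^2$. It has trace $2$, and $|x|^2-\Pi_0(x,x)=|x\wedge\nu|^2/|\nu|^2$. Choose smooth functions $\chi_1,\chi_2$ of $|\nu|$, with values in $[0,1]$, such that $\chi_1=0$ for $|\nu|\leq\frac18$, $\chi_1=1$ for $|\nu|\geq\frac14$, $\chi_2=1$ for $|\nu|\leq\frac13$ and $\chi_2=0$ for $|\nu|\geq\frac12$. Set
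\[
\Pi=\chi_1\Pi_0+(1-\chi_1)\tfrac2n\,I\,,\qquad G=I-\Pi\,,\qquad b^2=\tr(\Pi G)\,,\qquad k=2\chi_2^2\,.
\]
Thus $0\leq\Pi\leq I$ and $\tr\Pi=2$. On $\cC$, the matrix $\Pi$ is the orthogonal projection onto the plane of $\omega$. Finally, if $(e_i)$ is the canonical basis, define the tensor
\[
\Lambda(\nu)=\sum_ie_i\otimes\big((\Pi e_i)\wedge\nu\big)\,.
\]
It is a null function.

\begin{lem}\label{alg}
$(i)$ One has $\operatorname{dist}(\nu,\cC)\ls b+\sqrt k$.

$(ii)$ For any direction $v$, one has $|\tr(\Pi\,D\Pi(v))|\ls b|v|$ and $|Dk(v)|\ls\sqrt k\,|v|$. The function $\Pi\,(D\Pi)\,\Pi$ is null.

$(iii)$ Given null functions $\phi$ and $\phi_0$, there is a smooth equivariant family of linear maps $B(\nu,w)$, defined for small real $w$, such that for all covectors $x,y$
\begin{gather*}
\phi(\nu)=B(\nu,w)\big(\tfrac12\Lambda(\nu)+w\phi_0(\nu)\big)+O(b^2+k)\,,\\
\big|B(\nu,w)\big(y\otimes(x\wedge\nu)\big)\big|\ls(b+\sqrt k)\,|x|\,|y|\,.
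\end{gather*}
\end{lem}

\begin{proof}
Fix $\nu_0=\lambda\,\omega\otimes\omega\in\cC$ with $\omega=e_1\wedge e_2$. Let $p$ be the orthogonal projection whose kernel is spanned by the tensors $y\otimes(x\wedge\nu_0)$. We claim that $p\circ D\Lambda(\nu_0)$ is injective on the normal space to $\cC$.

Suppose that $p\,D\Lambda(\nu_0)z=0$. The term containing $D\Pi$ is killed by $p$. Hence, for every $2$-form $\omega'\perp\omega$, the $2$-form $z(\cdot,\omega')$ has zero wedge product with $e_1$ and with $e_2$, so it is a multiple of $\omega$. By symmetry, $z=\omega\otimes\omega''+\omega''\otimes\omega$ for some $2$-form $\omega''$. The first Bianchi identity gives $\omega\wedge\omega''=0$. This means that $z$ is tangent to $\cC$, and proves the claim.

$(i)$ There is nothing to prove for $|\nu|\leq\frac13$. Otherwise, $b=0$ means that $\Pi$ is a projection of rank $2$ whose range consists of covectors $x$ with $x\wedge\nu=0$; by symmetry, $\nu\in\cC$. Near $\cC$, one has $b^2\geq\tr(\Pi G\Pi)=|\Lambda|^2/|\nu|^2$, and the claim gives $|\Lambda|\gtrsim\operatorname{dist}(\nu,\cC)$. Compactness does the rest.

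$(ii)$ The smooth functions $b^2=2-\tr\Pi^2$ and $k$ are nonnegative, so their gradients are $O(b)$ and $O(\sqrt k)$. If $x$ lies in the plane of $\omega$, the nonnegative function $G(x,x)$ vanishes at $\nu_0$, and so does its derivative. This gives the last assertion.

$(iii)$ For small $w$, the map $p\circ D(\frac12\Lambda+w\phi_0)(\nu_0)$ is still injective on the normal space. Let $B'$ be its least squares left inverse. For $\nu$ near $\cC$ with closest point $\nu_0$, set $B=D\phi(\nu_0)B'p$. Multiply by an invariant cutoff equal to $1$ near $\cC\cap\{|\nu|\geq\frac13\}$. Where the cutoff differs from $1$, one has $b^2+k\gtrsim1$. Elsewhere, both assertions follow from Taylor's formula and $(i)$.
\end{proof}

\section{A density which dominates the curvature}\label{density}

\subsection{Its definition}
Set $\theta(\nu)=\langle N(\nu),\nu\rangle$, a null function. Fix $\delta>0$, then a small time $t_0>0$. Let $u>0$ solve, on $M\times[t_0,\tau]$,
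\begin{equation}\label{u}
\Box u=\beta u\,,\qquad\beta=u\,\theta(\nu)-\frac{k(\nu)}t\,,\qquad\nu=\frac Ru\,,\qquad u(t_0)=\sqrt{\delta^2+|R|^2}\,.
\end{equation}
The term $k/t$ removes mass from $u$ where the curvature has cancelled out. Define
\[
f=\log u\,,\qquad w=tu\,,\qquad\ell=3+\log(\eps/w)\,,\qquad L=D_t-\Delta-2\nabla_{\nabla f}\,,
\]
and write $f_i$, $f_{ij}$ for the derivatives of $f$. Since the flow is smooth up to $t=0$, we may choose $t_0$ so small that
\begin{equation}\label{initial}
w\leq3\eps\quad\text{and}\quad t\big(|\nabla f|^2+|\nabla\nu|^2+|\nabla^2f|\big)\leq1\qquad\text{at }t=t_0\,.
\end{equation}
For any tensor $U$, one has $\Box(uU)=u(LU+\beta U)$. Consequently,
\begin{equation}\label{Lnu}
Lf=-|\nabla f|^2+\scal+\beta\,,\qquad L\nu=u\,(N(\nu)-\theta(\nu)\nu)+\frac kt\,\nu\,,
\end{equation}
and \eqref{commute} becomes
\begin{equation}\label{Lgrad}
L\nabla_iU=\nabla_iLU+2f_{ij}\nabla_jU+2\cR_{ij}(\nabla_jU+f_jU)\,.
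\end{equation}

\begin{lem}\label{pointwise}
The solution exists on $[t_0,\tau]$ and verifies
\[
|\nu|\leq1\,,\qquad w\leq3\eps\,,\qquad t|\nabla f|^2+t|\nabla\nu|^2\ls\ell\,.
\]
In particular $\ell\geq1$.
\end{lem}

\begin{proof}
From \eqref{Lnu},
\begin{equation}\label{nu2}
L|\nu|^2=-2|\nabla\nu|^2+2u\theta\,(1-|\nu|^2)+2k|\nu|^2/t\,.
\end{equation}
As $k=0$ near $|\nu|=1$, the bound $|\nu|\leq1$ is preserved. Hence $|u\theta|\ls|R|\leq\eps/t$. Where $w>3\eps$, one has $|\nu|<\frac13$ and $k=2$, so $(D_t-\Delta)w\leq(C\eps-1)w/t<0$. Thus $w\leq3\eps$. Since $|\beta|\ls1/t$, the function $u$ is also bounded from below, and the solution persists.

Now \eqref{Lgrad} gives $L\nabla f=\nabla(\scal+\beta)$ and
\begin{equation}\label{Lgradnu}
L\nabla_i\nu=2f_{ij}\nabla_j\nu+O(|\nabla\nu|/t)+u\,\nabla f*\phi(\nu)\,.
\end{equation}
Set $W=(10+|\nu|^2)\,t|\nabla\nu|^2$. In $LW$, the cross term is at most $8t|\nabla\nu|^2|\nabla^2\nu|$. It is absorbed by the terms $-2t|\nabla\nu|^4$ and $-20t|\nabla^2\nu|^2$. We get
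\begin{align*}
LW&\leq-\tfrac12t|\nabla\nu|^4+C\big(t|\nabla^2f|^2+|\nabla f|^2+1/t\big)\,,\\
L(t|\nabla f|^2)&\leq-2t|\nabla^2f|^2+C\big(|\nabla f|^2+|\nabla\nu|^2\big)\,,\\
L\ell&\geq|\nabla f|^2-C/t\,.
\end{align*}
Choose $C_1$ large, then $C_2$ large. The function $W'=W+C_1t|\nabla f|^2-C_2\ell$ satisfies
\[
LW'\leq-\tfrac14t|\nabla\nu|^4-|\nabla f|^2+C/t\,.
\]
The right-hand side is negative wherever $W'$ is large. By \eqref{initial} and the maximum principle, $W'\ls1$.
\end{proof}

\subsection{What the Bianchi identity says}
From now on, $\Pi,G,b,k$ are evaluated at $\nu$. Define
\[
A=\nabla^2f+\Ric\,,\qquad H=A+\frac I{2t}\,,\qquad T_i=\Pi_{ij}\nabla_j\nu\,,
\]
\[
h^2=\tr(\Pi H^2)+\tr(GA^2)+\frac k{t^2}\,.
\]
As a guide, think of the flow issued from a flat cone times $\mathbb R^{n-2}$, with $u=|R|$. There $\Pi$ is the projection on the plane normal to the bone, and $h$ and $T$ vanish.

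The second Bianchi identity reads
\begin{equation}\label{bianchi}
\nabla f\wedge\nu+\sum_je_j\wedge\nabla_j\nu=0\,.
\end{equation}

\begin{lem}\label{small}
$(i)$ One has $b+\sqrt k\ls th$. Every null function is $O(th)$, and
\[
A=-\frac\Pi{2t}+O(h)\,,\qquad|\tr(A\,D\Pi(v))|\ls h|v|\,,\qquad|L\nu|+|\beta|\ls\eps h+\frac{\sqrt k}t\ls h\,.
\]

$(ii)$ $|G\nabla f|^2\leq G(\nabla f,\nabla f)\ls|\nabla\nu|^2+k|\nabla f|^2$.

$(iii)$ $h^2\ls\tr(\Pi H^2)+k/t^2+|\nabla^2\nu|^2+|\nabla f|^2|\nabla\nu|^2$.
\end{lem}

\begin{proof}
$(i)$ Write $\Pi^{1/2}G^{1/2}=2t\,\Pi^{1/2}(H-A)G^{1/2}$ and take norms: this gives $b\ls th$. Next, $A=\Pi H+GA-\Pi/2t$. The remaining assertions follow from lemma \ref{alg}, from \eqref{Lnu} and from $tu\leq3\eps$.

$(ii)$ If $|\nu|\geq\frac14$, then $G(\nabla f,\nabla f)=|\nabla f\wedge\nu|^2/|\nu|^2$ and \eqref{bianchi} applies. Otherwise $k=2$.

$(iii)$ We must bound $\tr(GA^2)$. One has $G\leq\chi_1G_0+(1-\chi_1)I$ with $G_0=I-\Pi_0$, and
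\[
(1-\chi_1)|A|^2\ls\tr(\Pi H^2)+k/t^2.
\]
Differentiating \eqref{bianchi} gives
\[
\chi_1\tr\big(G_0(\nabla^2f)^2\big)\ls|\nabla^2\nu|^2+|\nabla f|^2|\nabla\nu|^2.
\]
Finally, the smooth function $\chi_1\tr(G_0r^2)$ is nonnegative and vanishes on $\cC$, so it is $O(t^2h^2)$. Therefore $\chi_1\tr(G_0\Ric^2)\ls\eps^2h^2$, which is absorbed on the left.
\end{proof}

\section{A weight which looks at the future}\label{weights}

Set $a=(w/\eps)^{1/2}$. Thus $a\leq2$, and $a\ell^j\ls1$ for any fixed $j$. For $t\leq t'$, denote by $E_{t,t'}v$ the value at time $t$ of the solution of $(D_t+\Delta)V=0$ which equals $v(\cdot,t')$ at time $t'$. This operator is positive and fixes the constants. Define $\psi$ by
\begin{equation}\label{psi}
(D_t+\Delta)\psi=\frac{\psi-a}t\,,\qquad\psi(\tau)=a(\tau)\,,
\end{equation}
that is,
\begin{equation}\label{psi2}
\psi(t)=\int_t^\tau\frac t{t'^2}\,E_{t,t'}a\ dt'+\frac t\tau\,E_{t,\tau}a\,.
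\end{equation}

\begin{lem}\label{weight}
One has
\[
\frac a\ell\ls\psi\ls\frac1\ell\,,\qquad t|\nabla\psi|^2\ls\psi\,,\qquad\int_t^\tau t'^{-3/2}E_{t,t'}a\ dt'\ls\sqrt{\psi/t}\,.
\]
\end{lem}

The proof, by barriers, is given in appendix \ref{appweight}. We shall use without further mention the following consequences, where $j$ is any fixed exponent:
\[
\psi\,t\,(|\nabla f|^2+|\nabla\nu|^2)\ls1\,,\qquad w\ell^j\ls\eps a\,,\qquad w\ell^j\ls\eps\psi\,.
\]

\section{Four inequalities}\label{estimates}

Write $\iint$ for the integral over $M\times[t_0,\tau]$, and set
\begin{gather*}
m_0=\int u(t_0)\,,\qquad m=\sup_t\int u\,,\qquad\cD=\iint u\Big(|\nabla\nu|^2+\frac kt\Big)\,,\\
\cS=\iint\frac{u\,t\,|\nabla^2\nu|^2}\ell\,,\qquad\cH=\iint u\,\psi\,t\,h^2\,,\qquad\cJ=\iint\frac{u\,a\,|T|}{\sqrt t}\,,\\
\cN=\cD+\cH+\cJ\,.
\end{gather*}
All these quantities are finite. Note that $\cJ$ is linear in $T$, while $\cD$, $\cS$ and $\cH$ are quadratic.

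\subsection{The nonlinear terms}

\begin{lem}\label{null}
Let $\phi$ be null, and let $\Xi$ be a tensor field with $|\Xi|\ls\ell^2$ and $\sqrt t\,|\nabla\Xi|\ls\ell^2(1+th)$. Then
\[
\int_{t_0}^\tau\Big|\int u^2\langle\Xi,\phi(\nu)\rangle\Big|\,dt\ls\eps\,\cN\,.
\]
\end{lem}

\begin{proof}
Apply $\Pi_{ip}\nabla_p$ to \eqref{bianchi}, and insert
\begin{gather*}
\Pi\nabla^2f=\Pi H-\Pi/2t-u\,\Pi r\,,\\
\Pi_{ip}\nabla_p\nabla_j\nu=\nabla_jT_i+\Pi_{ip}\cR_{pj}\nu+O(|\nabla\nu|^2)\,.
\end{gather*}
The terms $(\Pi r)_i\wedge\nu$ and $\cR_{pj}\nu/u$ are null functions of $\nu$. So there is a null $\phi_0$ with
\[
\big(\tfrac12\Lambda+w\phi_0\big)_i=t\Big((\Pi H)_i\wedge\nu+\nabla f\wedge T_i+\sum_je_j\wedge\nabla_jT_i+O(|\nabla\nu|^2)\Big)\,.
\]
Apply the map $B=B(\nu,w)$ of lemma \ref{alg} $(iii)$. It sends the first term on the right to $O(t^2h^2)$. Hence
\[
\phi(\nu)=t\,B*\nabla T+O\big(t|\nabla f||T|+t|\nabla\nu|^2+t^2h^2\big)\,.
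\]
Multiply by $u^2\Xi$ and integrate the first term by parts. Since $|\nabla B|\ls|\nabla\nu|+|\nabla f|$, we get
\[
\Big|\int u^2\langle\Xi,\phi\rangle\Big|\ls\int u\,w\,\ell^3\Big(\frac{|T|}{\sqrt t}+|\nabla\nu|^2+th^2\Big)\,.
\]
The factor $w\ell^3$ is $O(\eps a)$ and $O(\eps\psi)$, which concludes.
\end{proof}

\subsection{The mass and the derivatives of $\nu$}

\begin{lem}\label{mass}
One has $m\leq m_0+C\eps\cN$ and $\cD\ls m_0+\eps\cN$.
\end{lem}

\begin{proof}
By \eqref{dual} and \eqref{u}, $\frac d{dt}\int u\leq\int u^2\theta$. Using \eqref{nu2},
\[
\frac d{dt}\int u\big(1+\tfrac12|\nu|^2\big)=-\int u\Big(|\nabla\nu|^2+\big(1-\tfrac12|\nu|^2\big)\frac kt\Big)+\int u^2\theta\,\big(2-\tfrac12|\nu|^2\big)\,.
\]
Integrate in time and apply lemma \ref{null} with $\Xi=1$.
\end{proof}

\begin{lem}\label{second}
One has $\cS\ls m_0+\cD+\eps\cN$.
\end{lem}

\begin{proof}
Set $V=t|\nabla\nu|^2$. By \eqref{Lgradnu} and lemma \ref{small} $(i)$,
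\[
LV\leq-2t|\nabla^2\nu|^2+4t\,f_{ij}\langle\nabla_i\nu,\nabla_j\nu\rangle+C|\nabla\nu|^2+Ct\,wh\,|\nabla f||\nabla\nu|\,.
\]
Moreover, $L(1/\ell)\leq C/t$, $|\nabla(1/\ell)|=|\nabla f|/\ell^2$ and $\beta\leq C/t$. Compute the derivative of $\int uV/\ell$, and integrate by parts the term containing $f_{ij}$. This gives
\begin{multline*}
\frac d{dt}\int\frac{uV}\ell\leq-2\int\frac{ut|\nabla^2\nu|^2}\ell+C\int u|\nabla\nu|^2\\
+C\int\frac{ut}\ell\Big(|\nabla f|^2|\nabla\nu|^2+|\nabla f||\nabla\nu|\big(|\nabla^2\nu|+wh\big)\Big)\,.
\end{multline*}
Use $t|\nabla f|^2\ls\ell$ and Young's inequality. The right-hand side is at most
\[
-\int\frac{ut|\nabla^2\nu|^2}\ell+C\int u|\nabla\nu|^2+C\eps\int u\psi th^2\,.
\]
Integrate in time, using \eqref{initial}.
\end{proof}

\subsection{The Harnack expression}
Set $\kappa=t\tr(\Pi H)=1+t\tr(\Pi A)$, so that $|\kappa|\ls th$.

\begin{lem}\label{gain}
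For any $\eta\in\,]0,1]$, one has
\[
\iint\frac{ua\kappa}t\leq\eta\cH+C_\eta(m+\cD)+C\eps\cN\,.
\]
\end{lem}

\begin{proof}
Set $v=ua$, so that $\nabla v=\frac32v\nabla f$ and $\int v\leq2m$. From \eqref{u} and an integration by parts,
\[
\frac d{dt}\int v=\frac12\int v\Big(\tr A+\frac1t\Big)+\frac32\int v\beta\,,\qquad\tr A+\frac1t=\frac\kappa t+\tr(GA)\,.
\]
The term $v\beta$ contributes $O(\cD+\eps\cN)$, by lemma \ref{null} with $\Xi=a$. So does $v\tr(G\Ric)$, since $\tr(Gr)$ is null. It remains to estimate
\[
-\int v\,G_{ij}f_{ij}=\int v\Big(\tfrac32G(\nabla f,\nabla f)+(G\nabla f)_i\nabla_jG_{ij}+f_p\Pi_{pi}\nabla_jG_{ij}\Big)\,.
\]
By lemma \ref{small} $(ii)$, the first two terms contribute $O(\cD)$.

In the third, write $vf_p=\frac23\nabla_pv$. Integrate by parts, commute $\nabla_p$ and $\nabla_j$, then integrate by parts again. The commutator is $u$ times a null function, because rotations in the plane of $\omega$ fix $G$. We obtain
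\[
\int v\,f_p\Pi_{pi}\nabla_jG_{ij}=\int v\Big(f_j\Pi_{pi}\nabla_pG_{ij}+u\,\phi(\nu)+O(|\nabla\nu|^2)\Big)\,.
\]
Split $\nabla f=\Pi\nabla f+G\nabla f$ once more. The second part contributes $O(\cD)$. By lemma \ref{alg} $(ii)$, $\Pi(\nabla_pG)\Pi=O(th|\nabla\nu|)$. So the first part gives an integrand bounded by
\[
C\,ua\sqrt{t\ell}\,h\,|\nabla\nu|\leq\eta\,u\psi th^2+C_\eta\,ua\ell^2|\nabla\nu|^2,
\]
since $a/\ell\ls\psi$. The term $u\phi(\nu)$ is handled by lemma \ref{null}.
\end{proof}

\begin{lem}\label{harnack}
One has $\cH\ls m+\cD+\cS+\eps\cN$.
\end{lem}

\begin{proof}
\emph{The equation of $\kappa$.} Apply \eqref{Lgrad} to $U=\nabla f$ and add the equation of $\Ric$:
\[
LA=2(\nabla^2f)^2+2R(A+\nabla f\otimes\nabla f)-2\nabla_{\nabla f}\Ric+\nabla^2(\scal+\beta)\,.
\]
Set $\mathcal E=LA-2A^2$. Since $\tr\Pi=2$,
\begin{equation}\label{kappa}
L\kappa+\frac\kappa t=2t\tr(\Pi H^2)+t\tr\big(A\,L\Pi-2\nabla_j\Pi\,\nabla_jA\big)+t\tr(\Pi\mathcal E)\,.
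\end{equation}
On the other hand, \eqref{dual} and \eqref{psi} give
\begin{equation}\label{kappa2}
\iint u\psi\Big(L\kappa+\frac\kappa t\Big)=\iint\frac{ua\kappa}t-\iint u\psi\beta\kappa+\Big[\int u\psi\kappa\Big]_{t_0}^\tau\,.
\end{equation}
The boundary term at $t_0$ is $O(m)$ by \eqref{initial}. At $\tau$ one has $\psi=a$, and an integration by parts bounds the boundary term by $C\int ua\ell\ls m$. By lemma \ref{small} $(i)$, the term in $\beta\kappa$ is at most $\eta\cH+C_\eta\cD+C\eps\cN$. The first term on the right is bounded by lemma \ref{gain}.

We now integrate each of the three terms of \eqref{kappa} against $u\psi$.

\emph{The first term.} By lemma \ref{small} $(iii)$ and $\psi\ls1/\ell$,
\[
\cH\ls\iint u\psi\,t\tr(\Pi H^2)+\cD+\cS\,.
\]

\emph{The second term.} After an integration by parts, its integrand becomes
\[
u\,t\,\tr\Big(A\big(\psi L\Pi+2\psi\Delta\Pi+2\psi\nabla_{\nabla f}\Pi+2\nabla_{\nabla\psi}\Pi\big)\Big)\,.
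\]
By the chain rule and lemma \ref{small} $(i)$, this is bounded by a constant times
\[
u\,t\,h\Big(\psi|L\nu|+\psi|\nabla^2\nu|+(\psi|\nabla f|+|\nabla\psi|)|\nabla\nu|\Big)+u\,t\,\psi|\nabla\nu|^2\Big(h+\frac1t\Big)\,.
\]
Lemma \ref{weight} and Young's inequality bound the integral by $\eta\cH+C_\eta(\cD+\cS)+C\eps\cN$.

\emph{The third term.} Set $\tilde s=s+\theta$, so that $\scal+\beta=u\tilde s-k/t$. Substitute $R=u\nu$ and $\nabla^2f=A-ur$ in $\mathcal E$. One finds
\begin{multline}\label{cancel}
t\tr(\Pi\mathcal E)=-\tr(\Pi\nabla^2k)+w\Big(\langle\phi_1,A\rangle+\phi_2(\nabla f,\nabla f)+u\phi_3-2s\,G(\nabla f,\nabla f)\\
+2\,\Pi(\nabla f,\nabla\tilde s)-2\tr(\Pi\nabla_{\nabla f}r)+\tr(\Pi\nabla^2\tilde s)\Big)\,,
\end{multline}
where
\begin{align*}
\langle\phi_1,A\rangle&=\tr\Pi\big(-2Ar-2rA+2\nu(A)+\tilde sA\big)\,,\\
\phi_2(x,x)&=2\tr\Pi\,\nu(x\otimes x)-2|x|^2\tr\Pi r+\tilde s\,\Pi(x,x)+2s\,G(x,x)\,,\\
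\phi_3&=2\tr\Pi r^2-\tilde s\tr\Pi r\,.
\end{align*}
These three functions are null. Indeed, at $\nu=\lambda\,\omega\otimes\omega\in\cC$ one has $r=\lambda\Pi$, $\tilde s=s=2\lambda$, and $\tr\Pi\,\nu(B)=\lambda\tr\Pi B$ for any symmetric $B$. The three expressions become
\begin{gather*}
(-4+2+2)\,\lambda\tr\Pi A\,,\qquad\lambda\big(4\,\Pi(x,x)-4|x|^2+4\,G(x,x)\big)\,,\qquad4\lambda^2-4\lambda^2,
\end{gather*}
and all of them vanish.

The terms of \eqref{cancel}, integrated against $u\psi$, are bounded as follows.
\begin{itemize}
\item One has $|\nabla^2k|\ls\sqrt k\,|\nabla^2\nu|+|\nabla\nu|^2$, which contributes $O(\cD+\cS)$.
\item One has $\langle\phi_1,A\rangle=-\langle\phi_1,\Pi\rangle/2t+O(th^2)$. The remainder contributes $O(\eps\cH)$.
\item The three null terms contribute $O(\eps\cN)$, by lemma \ref{null} with $\Xi$ equal to $\psi$, to $t\psi\nabla f\otimes\nabla f$ and to $w\psi$. Here we use $|\nabla^2f|\ls h+1/t$.
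\item The term $G(\nabla f,\nabla f)$ contributes $O(\cD)$, by lemma \ref{small} $(ii)$.
\item The terms in $\nabla\tilde s$ and $\nabla r$ are $O(|\nabla f||T|+|G\nabla f||\nabla\nu|)$, so they contribute $O(\eps\cJ+\cD)$.
\item One has $\tr(\Pi\nabla^2\tilde s)=\operatorname{div}(\Pi\nabla\tilde s)+O(|\nabla\nu|^2)$ with $|\Pi\nabla\tilde s|\ls|T|$. After an integration by parts, this contributes $O(\eps\cJ+\cD)$.
\end{itemize}
Put these bounds into \eqref{kappa} and \eqref{kappa2}, and fix $\eta$ small.
\end{proof}

\subsection{The derivative of $\nu$ across the bone}

\begin{lem}\label{linear}
One has $\cJ\ls m_0+\cD+\cS+\cH+\eps\cN$.
\end{lem}

\begin{proof}
By the product rule,
\[
L(tT)=T+t\,\Pi\,L\nabla\nu+t(L\Pi)\nabla\nu-2t\,\nabla_j\Pi\,\nabla_j\nabla\nu\,.
\]
Compute $L\nabla\nu$ from \eqref{Lgrad}. Its Hessian term gives
\[
2t\,\Pi\,\nabla^2f\,\nabla\nu=-T+2t\,\Pi H\,\nabla\nu-2t\,\Pi\Ric\nabla\nu\,,
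\]
and the two terms $\pm T$ cancel.

In $\Ric_{ij}\nabla_j\nu$ and in $\cR_{ij}\nabla_j\nu$, write $\nabla\nu=T+G\nabla\nu$. A contraction of $\nu$ or $r$ with $G$ is null, so these terms are $O(u|T|+\eps h|\nabla\nu|)$. The term $f_j\cR_{ij}\nu$ has the form $u\nabla f*\phi(\nu)$. By \eqref{Lnu},
\[
\Pi\nabla L\nu=u\nabla f*\phi(\nu)+O\big(u|T|+h|\nabla\nu|\big)\,.
\]
Lastly, $|L\Pi|\ls h+|\nabla\nu|^2$ and $|\beta|\ls h$. Altogether,
\begin{equation}\label{T}
\Box(tuT)=uw\,\nabla f*\phi(\nu)+u\,O\Big(w|T|+t|\nabla\nu|\big(h+|\nabla\nu|^2+|\nabla^2\nu|\big)\Big)\,.
\end{equation}

Let $\Theta$ solve
\[
-(D_t+\Delta)\Theta=a\,t^{-3/2}\,T/|T|\,,\qquad\Theta(\tau)=0\,,
\]
the source being $0$ where $T=0$. By Kato's inequality and lemma \ref{weight}, $|\Theta|\ls\sqrt{\psi/t}$. The coefficients of this system are controlled at scale $\sqrt t$ by proposition \ref{simon}, and its source is $O(t^{-3/2})$. So the local parabolic $L^p$ estimates give $|\nabla\Theta|\ls1/t$. By \eqref{dual},
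\[
\cJ=\int\langle tuT,\Theta\rangle\Big|_{t_0}+\iint\langle\Box(tuT),\Theta\rangle\,.
\]
The first term is $O(m_0)$ by \eqref{initial}.

In \eqref{T}, the null term contributes $O(\eps\cN)$, by lemma \ref{null} with $\Xi=t\,\Theta*\nabla f$. The term $w|T|$ contributes $O(\eps\cJ)$. The last one gives the integrand
\[
u\sqrt{\psi t}\,|\nabla\nu|\big(h+|\nabla\nu|^2+|\nabla^2\nu|\big)\ls u\big(|\nabla\nu|^2+\psi th^2+\psi t|\nabla^2\nu|^2\big)\,,
\]
whose integral is $O(\cD+\cH+\cS)$.
\end{proof}

\section{Closing the estimates}

\begin{proof}[Proof of theorem \ref{central}]
Lemmas \ref{mass}, \ref{second}, \ref{harnack} and \ref{linear}, in this order, bound $m$, $\cD$, $\cS$, $\cH$ and $\cJ$ by $C(m_0+\eps\cN)$. As $\cN$ is finite and $\eps$ is small, $\cN\ls m_0$. Lemma \ref{mass} then gives
\[
\K(g(t))\leq\int u\leq(1+C\eps)\,m_0\qquad\text{for }t\in[t_0,\tau]\,.
\]
Next, by \eqref{dual},
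\[
\frac d{dt}\int\varphi\scal=\int\scal\,(D_t+\Delta)\varphi+\int u^2\varphi\,(2|r|^2-s^2)\,.
\]
By \eqref{fixed}, the time integral of the first term is at most
\[
Cm_0\|\varphi\|_{C^2}\int_0^\tau(1+\eps t^{-1/2})\,dt\ls\eps\,m_0\|\varphi\|_{C^2}\,.
\]
Lemma \ref{null} gives the same bound for the second term. No constant depends on $t_0$ or $\delta$. Let $t_0\to0$, then $\delta\to0$: the number $m_0$ tends to $\K(\gamma)$, and the theorem follows.
\end{proof}

\part{Approximating the scalar curvature}

\section{Rounding off a polyhedron}

\begin{prop}\label{round}
Let $\bar g$ be smooth, and let the polyhedron $X$ be an $\eps$-approximation of $(M,\bar g)$, with $\eps\leq\eps(n)$. For small $\rho>0$, there are smooth metrics $\gamma_\rho$ on $M$ with $|\gamma_\rho-\bar g|\leq C(n)\,\eps$ such that, as $\rho\to0$,
\[
\K(\gamma_\rho)\to\K(X)\qquad\text{and}\qquad\mu_{\gamma_\rho}\to\mu_X\ \text{ weakly.}
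\]
\end{prop}

\begin{proof}
\emph{The bones.} Near an interior point of a bone $\xi$, the polyhedron is the product of a flat cone of angle $2\pi-\alpha_\xi$ with $\mathbb R^{n-2}$. Comparing the volumes of small balls through $F$ gives $|\alpha_\xi|\ls\eps$.

Fix a smooth nondecreasing function $\chi$, equal to $0$ near $0$ and to $1$ on $[1,\infty[$. Replace the cone by the surface
\[
d\sigma^2+j(\sigma)^2d\vartheta^2\,,\qquad j(0)=0\,,\qquad j'(\sigma)=1-\frac{\alpha_\xi}{2\pi}\,\chi(\sigma/\rho)\,.
\]
Its Gauss curvature $-j''/j$ has constant sign and integral $\alpha_\xi$. For $\sigma\geq\rho$, it is isometric to the cone outside a disc. A radial $(1+C\eps)$-bi-Lipschitz map extends this isometry to the whole cone.

Let $\Sigma$ be the $(n-3)$-skeleton of $X$. Outside the $c\rho$-neighbourhood of $\Sigma$, where $c$ depends on $X$ but not on $\rho$, these replacements take place in disjoint tubes. They produce a smooth open Riemannian manifold $X_\rho$. After a dilation by $1/\rho$, and away from its boundary, $X_\rho$ has charts of radius $10$ in which its metric is $C\eps$-close to the Euclidean one in $C^6$. The same is true of $(M,\bar g)$ when $\rho$ is small.

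\emph{The map.} We smooth $F$ by centres of mass, as in \cite{Ka}. Let $\omega_0\geq0$ be a fixed smooth function, constant near $0$ and supported in $[0,1]$. For $x$ at distance $\geq2(c+100)\rho$ from $F^{-1}\Sigma$, define $F_\rho(x)=p\in X_\rho$ by
\[
\int\exp_p^{-1}\big(F(y)\big)\,\omega_0\big(d(x,y)/\rho\big)\,dy=0\,.
\]
In the dilated charts, $F$ is $(1+C\eps)$-bi-Lipschitz. By John's theorem \cite{J}, such a map of a ball of bounded radius is uniformly $C\eps$-close to a Euclidean isometry. As a function of $(x,p)$, the left-hand side above is therefore $C\eps$-close in $C^4$ to its Euclidean analogue for this isometry: derivatives never fall on $F$. By the implicit function theorem, $F_\rho$ is $C\eps$-close to the isometry in $C^3$.

Consequently, the pull-back $\gamma'$ of the metric of $X_\rho$ by $F_\rho$ is $C\eps$-close to $\bar g$, and $|\bar\nabla^j\gamma'|\ls\rho^{-j}$ for $j=1,2$. The map $F_\rho$ is $C\eps\rho$-close to $F$ and almost isometric on balls of radius $\rho$. Hence it is injective, and its image misses only an $O(\rho)$-neighbourhood of $\Sigma$.

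\emph{The gluing.} Join $\gamma'$ to $\bar g$ by a cutoff at scale $\rho$, so that the resulting $\gamma_\rho$ equals $\bar g$ near $F^{-1}\Sigma$ and $\gamma'$ outside an $O(\rho)$-neighbourhood of it. This neighbourhood has volume $O(\rho^3)$ and curvature $O(\rho^{-2})$, with constants depending on $X$. Its contribution tends to $0$. Elsewhere, the curvature of $\gamma_\rho$ is that of $X_\rho$. On each cross-section of the tube around $\xi$, the integrals of $|R|$ and $\scal$ are $|\alpha_\xi|$ and $2\alpha_\xi$. This gives both limits.
\end{proof}

\section{The Regge theorem}

\begin{proof}[Proof of theorem \ref{A}]
By proposition \ref{round}, we may assume that $X$ is a smooth metric $\gamma$. After a dilation depending on $g$, take $\bar g=g$ as normalised background. Theorem \ref{central} compares $\mu_\gamma$ with $\mu_{g(\tau)}$, where $\tau=\eps$.

At time $\tau$, proposition \ref{simon} gives $|e|\ls\eps$, $|\bar\nabla e|^2\ls\eps$ and $|\bar\nabla^2e|\ls1$. Therefore
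\[
\mu_{g(\tau)}=\big(\scal_{\bar g}+\bar\nabla^i\bar\nabla^je_{ij}-\bar\Delta\tr_{\bar g}e+O(\eps)\big)\,d\vol_{\bar g}\,.
\]
Multiply by $\varphi$ and integrate the two linear terms twice by parts. This shows that
\[
\Big|\int\varphi\,d\mu_{g(\tau)}-\int\varphi\,d\mu_g\Big|\leq C\eps\,\|\varphi\|_{C^2}\,.\qedhere
\]
\end{proof}

We need one more classical property of the flow (compare \cite{BG}). Its proof is recalled in appendix \ref{appstab}.

\begin{lem}\label{stab}
Two flows $g(t)$ and $g'(t)$ as in proposition \ref{simon} verify
\[
\|g(\tau)-g'(\tau)\|_{L^2}\ls\|g(0)-g'(0)\|_{L^2}\,.
\]
\end{lem}

\begin{proof}[Proof of theorem \ref{B}]
The measures $\mu_{X_i}$ have bounded total variation, so it suffices to test them on a smooth $\varphi$. Apply proposition \ref{round} with smooth metrics $\bar g_i$ tending uniformly to $g$. We may thus assume that the $X_i$ are smooth metrics $\gamma_i$ tending uniformly to $g$.

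Fix a small $\eps$ and a smooth metric $\bar g$ which is $\eps/2$-close to $g$. Dilate all the metrics so that $\bar g$ is normalised and $\|\varphi\|_{C^2}\leq2\sup|\varphi|$. This multiplies $\mu$ and $\K$ by the same factor. For large $i$, let $g_i(t)$ be the flow issued from $\gamma_i$. By lemma \ref{stab} and the $C^3$ bound of proposition \ref{simon}, the metrics $g_i(\tau)$ converge in $C^2$. So $\int\varphi\,d\mu_{g_i(\tau)}$ converges, and theorem \ref{central} gives
\[
\limsup_{i,j\to\infty}\Big|\int\varphi\,d\mu_{\gamma_i}-\int\varphi\,d\mu_{\gamma_j}\Big|\leq C(n)\,\eps\,\sup|\varphi|\ \sup_i\K(\gamma_i)\,.
\]
This inequality is invariant under dilation and $\eps$ is arbitrary, so the sequence converges. Interlacing two sequences shows that the limit depends only on $g$.

If $g$ is smooth, the constant sequence identifies the limit. Moreover, taking a fixed dilate of $g$ as background, the metrics $g_i(\tau)$ converge in $C^2$ to $g(\tau)$, the flow issued from $g$. Theorem \ref{central} gives
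\[
\K(g(\tau))\leq(1+C\eps)\liminf\K(\gamma_i)\,.
\]
Let $\eps=\tau$ tend to $0$.
\end{proof}

\begin{proof}[Proof of corollary \ref{C}]
In case $(i)$, write $\K=\K_++\K_-$ according to the sign of the defects. Then $\mu_X(M)=2(\K_+-\K_-)$, so that
\[
\K=2\min(\K_+,\K_-)+\tfrac12|\mu_X(M)|\,.
\]
In case $(ii)$, one has $|R|\leq C(1+|\scal|)$, and $\scal$ is bounded on one side. In both cases, $\K(X_i)\leq C(1+|\mu_{X_i}(M)|)$. Theorem \ref{A} with $\varphi=1$ then gives $\K(X_i)\leq C+C\eps_i\K(X_i)$, and $\K(X_i)$ is bounded.
\end{proof}

\section{Appendices}

\subsection{Proof of lemma \ref{weight}}\label{appweight}
Fix a point $y$ and a time $t_1\in[t_0,\tau]$. Let $\ell_1,a_1,u_1$ be the values of $\ell,a,u$ at $(y,t_1)$, and let $d$ be the $\bar g$-distance to $y$. By lemma \ref{pointwise},
\begin{equation}\label{sqrtl}
|\nabla\sqrt\ell|\ls t^{-1/2}.
\end{equation}
By \eqref{psi2}, $\psi(y,t_1)$ is the mean of $E_{t_1,t'}a\,(y)$ for the probability measure on $[t_1,\tau]$ which gives to each $[t',\tau]$ the mass $t_1/t'$.

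\emph{The upper bound.} Set $\varrho=c\sqrt{t_1\ell_1}$, with $c$ so small that \eqref{sqrtl} gives $\ell\geq\ell_1/4$ on $\{d\leq2\varrho\}$ at time $t_1$. We claim that
\begin{equation}\label{claim}
E_{t_1,t'}a\,(y)\ls(t'/\varrho^2)^2\qquad\text{for }t_1\leq t'\leq\min(\tau,\varrho^2)\,.
\end{equation}
Together with $a\leq2$, this gives $\psi(y,t_1)\ls t_1/\varrho^2\ls1/\ell_1$.

Mollify $d$ into a function $\zeta$ with $|\zeta-d|\leq\sqrt{t'}$, $|\bar\nabla\zeta|\ls1$ and $|\bar\nabla^2\zeta|\ls t'^{-1/2}$. By \eqref{fixed}, $|D_t\zeta|+|\Delta\zeta|\ls t^{-1/2}$ for $t\leq t'$. Set $\sigma=\varrho-\zeta-C_1\sqrt t$, and consider $U=C_2\,\eps\,t^3\sigma^{-8}$ on the domain $\{\sigma\geq\sqrt t\,,\ t_1\leq t\leq t'\}$. If $C_1$ is large,
\[
\frac{(D_t-\Delta)U}U\geq\frac3t+\frac{4C_1-C}{\sigma\sqrt t}-\frac C{\sigma^2}\geq\frac3t\geq\scal+\beta\,.
\]
If $C_2$ is large, then $U\geq u$ where $\sigma=\sqrt t$, because $u\leq3\eps/t$. The same holds at time $t_1$, where $u\ls\eps\,t_1^{-1}e^{-\ell_1/4}$ and $U\gtrsim C_2\,\eps\,t_1^{-1}\ell_1^{-4}$. Hence $u\leq U$ on the domain. Treating separately the points where $\sigma\geq\max(\varrho/2,\sqrt{t'})$ and the others, we get on all of $M$
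\[
a(\cdot,t')\ls\big((d+\sqrt{t'})/\varrho\big)^4.
\]
On the other hand, for $C_1$ large, the function
\[
V=\big(\zeta+2\sqrt{t'}+C_1(\sqrt{t'}-\sqrt t)\big)^4
\]
satisfies $(D_t+\Delta)V\leq0$ for $t\leq t'$. Hence $E_{t_1,t'}\big((d+\sqrt{t'})^4\big)(y)\leq V(y,t_1)\ls t'^2$, and \eqref{claim} follows.

\emph{The lower bound.} Now set $\varrho=\sqrt{t_1/\ell_1}$. By \eqref{sqrtl}, $u\gtrsim u_1$ on $\{d\leq\varrho\}$ at time $t_1$. Consider
\[
V=\Big(1-\frac{d^2+C_1(t-t_1)}{\varrho^2}\Big)_+\,.
\]
For $C_1$ large, \eqref{fixed} shows that $(D_t-\Delta)V\leq0$ and $(D_t+\Delta)V\geq-C/\varrho^2$ in the weak sense. As $t^3u$ is a supersolution of the heat equation, the first inequality gives $u\gtrsim u_1V$, hence $a\gtrsim a_1V$. The second gives $E_{t_1,t'}V(y)\geq\frac12$ for $t'-t_1\leq c\varrho^2$. These times $t'$ have probability $\gtrsim1/\ell_1$. So $\psi(y,t_1)\gtrsim a_1/\ell_1$.

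\emph{The gradient.} Set $Y=|\nabla\psi|^2/\psi$. Bochner's formula and \eqref{psi} give
\[
-(D_t+\Delta)Y\leq\Big(C|\Ric|-\frac1t\Big)Y+\frac1t\Big(\frac{2\langle\nabla\psi,\nabla a\rangle}\psi-\frac{a|\nabla\psi|^2}{\psi^2}\Big)\leq\frac{|\nabla a|^2}{t\,a}\,.
\]
Now $|\nabla a|^2/a=a|\nabla f|^2/4\ls1/t$. This bounds both the right-hand side, by $C/t^2$, and the final value of $Y$, by $C/\tau$. The maximum principle gives $Y\ls1/t$.

\emph{The integral.} Split it at a time $t_*>0$. By \eqref{psi2}, the times $t'\leq t_*$ contribute at most $\sqrt{t_*}\,\psi/t$. Since $a\leq2$, the others contribute at most $4/\sqrt{t_*}$. Choose $t_*=t/\psi$.\qed

\subsection{Proof of lemma \ref{stab}}\label{appstab}
Here norms and volumes refer to $\bar g$. Set $z=e-e'$ and $q=|\bar\nabla e|+|\bar\nabla e'|$. Written in divergence form, \eqref{deturck} gives
\begin{gather*}
\partial_tz=\bar\nabla_a\big(g^{ab}\bar\nabla_bz+O(q|z|)\big)+O\big(q|\bar\nabla z|+(1+q^2)|z|\big)\,,\\
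\partial_t|e|^2\leq\bar\nabla_a\big(g^{ab}\bar\nabla_b|e|^2\big)-|\bar\nabla e|^2+C\eps\,,
\end{gather*}
and likewise for $e'$. Set $W=1+\lambda(|e|^2+|e'|^2)$, with $\lambda\eps\leq1$. Then $W\leq2$ and $|\bar\nabla W|\ls q$. Integrating by parts and using Young's inequality,
\[
\frac d{dt}\int W|z|^2\leq-\frac12\int|\bar\nabla z|^2+\Big(C-\frac\lambda2\Big)\int q^2|z|^2+C\int|z|^2.
\]
Take $\lambda=2C$ and apply Gronwall's lemma.\qed

\end{document}
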